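\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Tw}{Tw}
\def\K{\mathbb{K}}\def\Z{\mathbb{Z}}
\def\cB{\mathcal{B}}\def\cD{\mathcal{D}}\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}\def\cH{\mathcal{H}}\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}\def\cT{\mathcal{T}}\def\cW{\mathcal{W}}
\def\cY{\mathcal{Y}}\def\fM{\mathfrak{M}}
\def\id{\mathrm{id}}\def\perf{\mathrm{perf}}

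\title{Twist functors of symplectomorphisms supported near a Lagrangian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the action on the wrapped Fukaya category of a symplectomorphism supported near a closed exact Lagrangian $P$ of dimension at least three depends only on the amount by which it shifts the grading of $P$. When $\pi_1(P)$ is finite we compute this action, in dimension two as well. It follows that the Mak--Wu formula for Dehn twists along spherical space forms is an exact triangle of functors, and that projective Dehn twists induce the $\mathbb P$-twists of Huybrechts and Thomas. We also deduce the categorical Bott theorem conjectured by Abouzaid and Smith.
\end{abstract}

\tableofcontents

\section{Introduction}

Seidel's exact triangle \cite{Sei03,Sei08} says that the Dehn twist along a Lagrangian sphere acts on the Fukaya category as the cone of an evaluation map. Each side of this statement has been generalized. In algebra, spherical twists \cite{ST01} led to $\mathbb P$-twists \cite{HT06} and to twists along spherical functors \cite{AL17}. In geometry, every Lagrangian with periodic geodesic flow has a Dehn twist \cite{Sei00}. Much less is known about how the two sides match.

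The closest results are due to Mak and Wu. For a spin space form $P=S^n/\Gamma$ with $n\ge3$, they proved by neck stretching that the twist of each compact brane is the cone of a $\Gamma$-equivariant evaluation map \cite[Theorem 1.2]{MW19}. Their quasi-isomorphism is built one object at a time. Whether it comes from a triangle of functors is left open there and in \cite[Remark 4.18]{SW20}. For $P=\mathbb{CP}^m$, Huybrechts--Thomas \cite{HT06} and Harris \cite[Conjecture 1.1]{Har11} conjectured that the Dehn twist induces the $\mathbb P$-twist. Harris settled $m=1$, and \cite{MW18} produced, mod $2$, an iterated cone with the predicted terms, without determining the maps in general. These arguments use the explicit geodesic flow. We take up a question in which no flow is given.

\begin{question}
Which auto-equivalence is induced by an arbitrary symplectomorphism supported in a Weinstein neighborhood of a closed Lagrangian $P$?
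\end{question}

Fix a field $\K$ and a connected Liouville manifold $M^{2n}$ with $2c_1(M)=0$. Let $\cW(M)$ be its wrapped Fukaya category and $\cF(M)$ the full subcategory of compact branes. Let $P\subset M$ be a closed connected exact Lagrangian with a brane structure, and assume throughout that
\begin{equation}\label{eq:dim}
n\ge 3,\qquad\text{or}\qquad n=2\text{ and }\pi_1(P)\text{ is finite.}
\end{equation}
We arrange that the Liouville form is the canonical one near $P$. After shrinking its support, any $\phi\in\Symp_c(T^*P)$ becomes a symplectomorphism of $M$. There is an integer $s(\phi)$ such that $\phi(P)\simeq P[-s(\phi)]$ up to a rank one local system, and $s$ is a homomorphism (Lemma \ref{l:shift}). Replacing $\phi$ by its inverse, we may assume that $s(\phi)\ge0$. In $M\times M^-$ we have the diagonal $\Delta$, the graph $G_\phi=\{(\phi(y),y)\}$ and the product $Q=P\times P$. Our main theorem relates the three.

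\begin{thm}\label{t:main}
Let $\phi\in\Symp_c(T^*P)$ and $s=s(\phi)\ge0$. There is an exact triangle
\[
R\longrightarrow\Delta\longrightarrow G_\phi\longrightarrow R[1]
\]
in $\Tw\cW(M\times M^-)$, where $R$ is an iterated extension of objects $Q_{E_j}[-j]$ with $0\le j\le s-n+1$, and $Q_{E_j}$ is $Q$ with a finite rank local system $E_j$. In particular, $G_\phi\simeq\Delta$ if $s=0$.

If $\pi_1(P)$ is finite, then $E_j$ is the local system with fibres $H^j(\Omega_{x,y}P;\K)$, where $\Omega_{x,y}P$ is the space of paths from $x$ to $y$.
\end{thm}

The maps in the triangle are determined by a universal property. The \emph{$s$-truncation along $P$} (Definition \ref{d:trunc}) is the initial morphism from the diagonal bimodule to a bimodule whose values on local systems over $P$ have no cohomology below degree $s$.

\begin{thm}\label{t:alg}
Up to isomorphism of $A_\infty$ functors, the action of $\phi$ on $\cW(M)$ depends only on $s(\phi)$. If $\pi_1(P)$ is finite and $s(\phi)\ge0$, then the bimodule $hom(-,\phi\,-)$ is the $s(\phi)$-truncation along $P$.
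\end{thm}

To recognize a twist functor, it is therefore enough to count degrees on $P$ itself. We carry this out in two cases. In both, functors go from $\cW(M)$ to $\cW(M)^{\perf}$.

\begin{corr}\label{c:spaceform}
Let $P=S^n/\Gamma$ be a spherical space form with $n\ge2$, and let $\cP$ be $P$ with the local system $\K[\Gamma]$. There is an exact triangle of functors
\[
hom(\cP,-)\otimes_\Gamma\cP\xrightarrow{\ ev_\Gamma\ }\id\longrightarrow\tau_P\xrightarrow{\ +1\ }.
\]
\end{corr}

Evaluating on a single compact brane, for $n\ge3$, recovers the main theorem of \cite{MW19}, which we do not use.

\begin{corr}\label{c:proj}
Let $P$ be $\mathbb{CP}^m$, $\mathbb{HP}^m$ or $\mathbb{OP}^2$, and let $u$ generate $H^*(P;\K)$, with degree $d=2,4,8$ respectively. Then $\tau_P$ is isomorphic to the $\mathbb P$-twist functor
\[
\Cone\Big(\Cone\big(hom(P,-)\otimes P[-d]\xrightarrow{\ u\otimes1-1\otimes u\ }hom(P,-)\otimes P\big)\xrightarrow{\ ev\ }\id\Big).
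\]
\end{corr}

Theorem \ref{t:alg} also limits which auto-equivalences can be geometric. Let $M_P$ be the plumbing of $T^*P$ and $T^*S^n$ at a point. Abouzaid and Smith conjectured parts (1) and (2) below for the action on $\cF(M_P)$ modulo shifts, and proved partial results for products of spheres and some other manifolds \cite[Section 1.2]{AS12}.

\begin{corr}\label{c:bott}
\begin{enumerate}[(1)]
\item The image of $\Symp_c(T^*P)$ among the auto-equivalences of $\cW(M)$ is trivial or infinite cyclic. So is its image among the auto-equivalences of $\cF(M_P)$ modulo shifts.
\item If $P$ is simply connected and either image is non-trivial, then $H^*(P;\Z)$ is a truncated polynomial ring.
\item If $P$ is a spherical space form, or one of the projective spaces of Corollary \ref{c:proj} with $d<n$, then both images are generated by $\tau_P$.
\end{enumerate}
\end{corr}

\subsection*{Examples and outlooks}

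\begin{itemize}
\item Theorems \ref{t:main} and \ref{t:alg} cover the twists defined by Zoll metrics, and twists along quotients such as $\mathbb{CP}^{2k+1}/\Z_2$. They also show that the functor of a projective twist does not depend on the parametrization of $P$, although its Hamiltonian isotopy class can \cite{Tor20}.

\item The proof combines several existing ideas. Working with graphs in $M\times M^-$ follows \cite{WW16,MW18}. For $M=T^*P$ we pass to constructible sheaves \cite{NZ09,GPS24b} and argue with extremal degrees, in the spirit of \cite{FSS08,Nad09,AS12}. To return to a general $M$ we confine holomorphic polygons by a holomorphic projection, a variant of the bottlenecks of \cite{BC14}. Truncations are close relatives of Grant's periodic twists \cite{Gra13}.

\item Exactness, $\Z$-gradings and field coefficients are all used. We make no claim about closed symplectic manifolds or fibered twists.
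\end{itemize}

Section \ref{s:floer} collects background and defines $s(\phi)$. Section \ref{s:confine} contains the analysis. Theorem \ref{t:main} is proved for $T^*P$, up to a rank one local system, in Section \ref{s:local}, and in full in Section \ref{s:global}. The remaining results are proved in Section \ref{s:alg}.

\medskip
\noindent{\bf Standing notation.}
\begin{itemize}
\item $X=M\times M^-$, $M_0=T^*P$ and $X_0=M_0\times M_0^-\cong T^*Q$.
\item $\sigma=\id\times\phi^{-1}$ and $G=G_\phi=\sigma(\Delta)$.
\item $\Lambda$ is the Legendrian at infinity of $\Delta$, and of $G$, in $X$ or in $X_0$.
\item Local systems have finite rank, and $L_E$ is $L$ with the local system $E$.
\item $hom$ is a morphism complex and $\Hom=H^0hom$.
\end{itemize}

\section{Floer theory with stops and local systems}\label{s:floer}

This section states the results about Fukaya categories on which we rely, and introduces the shift of a symplectomorphism.

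\subsection{Partially wrapped categories}\label{ss:wrapped}

A brane is an exact Lagrangian, cylindrical at infinity, with a grading, a spin structure and a local system. Local systems enter through holonomy weights, as in \cite{Abo12a,MW19}. One may fix a background class and read ``spin'' as ``relatively spin'', which accommodates $\mathbb{CP}^{2k}$. In characteristic $2$, orientations and spin structures may be dropped. A short exact sequence of local systems gives short exact sequences of Floer complexes, hence an exact triangle.

For a Liouville manifold $V$ and a closed set $\mathfrak f\subset\partial_\infty V$, the category $\cW(V,\mathfrak f)$ of \cite[Section 2]{GPS24a} has the following properties.
\begin{enumerate}[(W1)]
\item Mutually transverse branes $L_1,\dots,L_m$ avoiding $\mathfrak f$, together with regular almost complex structures, define a directed $A_\infty$ category $\cO$ with $hom(L_i,L_j)=CF(L_i,L_j)$ for $i<j$. There is a functor $\cO\to\cW(V,\mathfrak f)$ which is the identity on objects.
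\item $H^*hom(A,B)$ is the direct limit of $HF^*(A,B_t)$ along any negative isotopy of $B$ whose boundary stays in $\partial_\infty V\setminus\mathfrak f$ and leaves every compact subset of it. These groups do not change while $\partial_\infty B_t$ stays disjoint from $\partial_\infty A$. If $A$ or $B$ is compact, then $H^*hom(A,B)=HF^*(A,B)$.
\item Branes which are isotopic away from $\mathfrak f$ are isomorphic. Forgetting the stop gives a functor $\cW(V,\mathfrak f)\to\cW(V)$.
\end{enumerate}

Give $M^-$ the opposite grading and orientation data. Then $\cW(M^-)=\cW(M)^{op}$, the diagonal is a brane, and $HF(K\times L,\Delta)=HF(K,L)$ for compact branes $K,L$.

We use $\Lambda$ as a stop, and regard $\Delta$ and $G$ as objects of $\cW(X,\Lambda)$ or $\cW(X_0,\Lambda)$ by taking small positive pushoffs. The boundary of such a pushoff is a Legendrian $\Lambda_t$ with $t>0$ small, and $\Lambda_0=\Lambda$. Letting $t$ decrease to $0$ is an isotopy as in (W2). Hence
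\begin{equation}\label{eq:ff}
H^*hom(A,B)=HF^*(A,B)\quad\text{if }\partial_\infty B=\Lambda_t\text{ and }\partial_\infty A\text{ misses }\textstyle\bigcup_{0\le t'\le t}\Lambda_{t'}.
\end{equation}

\subsection{Cotangent bundles}

\begin{thm}[{\cite[Theorem 1.1 and Remark 1.2]{GPS24b}}]\label{t:gps}
Let $B$ be a closed analytic manifold, $B'\subset B$ a closed analytic submanifold, possibly empty, and $\Lambda$ its conormal sphere bundle. There is an equivalence $\cS$ from $\cW(T^*B,\Lambda)^{\perf}$ to the category of compact objects among complexes of sheaves on $B$ with microsupport at infinity in $\Lambda$. Cotangent fibres over $B\setminus B'$ corepresent stalks, and linking disks of $\Lambda$ corepresent microstalks.
\end{thm}

We have used $\Lambda=-\Lambda$ to make $\cS$ covariant. The grading and orientation data are those for which the zero section is a brane. A linking disk lies near infinity and meets the cylinder over $\Lambda$ transversally in one point. The sheaf of the zero section is a shifted rank one local system, and we tensor $\cS$ with its inverse so that $\cS(B)=\K_B$.

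The theorem is stated for branes without local systems. We need the following supplement.

\begin{lemma}\label{l:tensor}
Allowing local systems pulled back from $B$ does not change $\cW(T^*B,\Lambda)^{\perf}$, and $\cS(L_E)\cong E\otimes\cS(L)$ for every local system $E$ on $B$.
\end{lemma}

\begin{proof}
The holonomy of $E$ around the boundary of a disk in $T^*B$ is trivial. So $L\mapsto L_E$, $x\mapsto x\otimes\id_{E_x}$ is an $A_\infty$ functor. Cotangent fibres and linking disks generate \cite[Theorem 1.13]{GPS24a}, and since they are contractible the functor sends them to direct sums of themselves. This proves the first claim.

By the construction in \cite{GPS24b}, the sections of $\cS(L)$ over an open star $O$ of a fine triangulation are $hom(L_O,L)$, where $L_O$ is a Lagrangian disk lying over a contractible neighborhood of $O$. Trivializing $E$ there gives $hom(L_O,L_E)\cong E(O)\otimes hom(L_O,L)$, compatibly with restriction to smaller stars.
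\end{proof}

\subsection{The shift of a symplectomorphism}

We have $H^j_c(T^*P)=0$ for $j<n$. Thus every $\phi\in\Symp_c(T^*P)$ is exact with a compactly supported primitive, and it has a canonical action on brane structures which is trivial outside a compact set. (For $n=2$, either the background class vanishes on $P$ or the characteristic is $2$.) Its conjugates under the Liouville flow are Hamiltonian isotopic to it. We give $G=\sigma(\Delta)$ the transported brane structure, so that $HF(K\times L,G)=HF(K,\phi L)$.

\begin{lemma}\label{l:shift}
There is a homomorphism $s:\Symp_c(T^*P)\to\Z$ with the following properties, where $s=s(\phi)$.
\begin{enumerate}[(1)]
\item For each local system $F$ on $P$ there is another one $F'$ with $\phi(P_F)\simeq P_{F'}[-s]$.
\item For each local system $E$ on $Q\subset X_0$, the group $HF^*(Q_E,G)$ lies in degrees $[s,s+n]$, and $HF^*(G,Q_E)$ lies in degrees $\ge n-s$.
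\end{enumerate}
\end{lemma}

\begin{proof}
A closed connected exact graded Lagrangian in $T^*P$ has one-dimensional Floer cohomology with a cotangent fibre $T_x$ \cite{FSS08,Nad09,Abo12a}. Define $s$ by $HF^*(T_x,\phi P)\cong HF^{*-s}(T_x,P)$. The inclusion of $\phi P$ in $T^*P$ is a homotopy equivalence, so every local system on $\phi P$ is pulled back from $P$. Theorem \ref{t:gps} and Lemma \ref{l:tensor} now give (1), and (1) implies that $s$ is additive.

If $E$ is an external tensor product, then $HF^*(Q_E,G)$ has the form $HF^*(P_{F_1},\phi P_{F_2})$. By (1) this is $H^{*-s}(P;\Hom(F_1,F_2'))$, which lies in degrees $[s,s+n]$. Over the algebraic closure of $\K$, every $E$ is an iterated extension of external tensor products. This proves the first half of (2). The second half follows from the duality $HF^j(G,Q_E)\cong HF^{2n-j}(Q_E,G)^\vee$.
\end{proof}

\begin{example}\label{e:shift}
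The Dehn twist along $S^n$ has $s=n-1$ \cite[Section 5]{Sei00}. The twist along $S^n/\Gamma$ is by definition its quotient. Lifting $CF(T_x,\tau_PP)$ to $T^*S^n$ shows that again $s=n-1$.

Let $P$ be a projective space as in Corollary \ref{c:proj}, with closed geodesics of length $\ell$. The twist moves a covector $p$ along the normalized geodesic flow for a time $\nu(|p|)$, where $\nu=\ell$ near $0$ and $\nu=0$ far from $0$. Using $\nu-\ell$ instead exhibits $\tau_P$ as the time-one map of a Hamiltonian isotopy which fixes $P$. The grading given by this isotopy differs from the compactly supported one by the Maslov index of a closed geodesic. That index is the number of conjugate points in $(0,\ell]$, counted with multiplicity. So
\[
s(\tau_P)=(d-1)+(n-1).
\]
The sign agrees with that for the sphere, where the same count gives $s(\tau^2)=2(n-1)$. Compare \cite[Section 5]{Sei00}.
\end{example}

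\section{Confinement package}\label{s:confine}

Our aim here is to compare the Floer theory of $Q$, $\Delta$ and $G$ in $X$ with that in $X_0$. All choices are made for both manifolds, and they agree near the common subset $N$ defined below.

\subsection{The set up}

Let $r$ be the norm on $T^*P$, scaled so that $\{r\le6\}$ embeds in $M$. Choose a Morse function $h$ on $M$, positive and linear at infinity, such that:
\begin{enumerate}[(h1)]
\item $h=6-r$ on the \emph{inner neck} $\{1\le r\le2\}$, and $h=r$ on the \emph{outer neck} $\{4\le r\le5\}$;
\item the critical points in $\{r<1\}$ have index at least $n$;
\item there is exactly one local minimum, and it lies in $\{2<r<4\}$.
\end{enumerate}
To get $h$, Morsify $-r^2$ along $P$ and $(r-3)^2$ along $\{r=3\}$. Since $n\ge2$, this hypersurface is connected, and so is $M\setminus\{r<5\}$. Hence all superfluous minima can be cancelled. For $M_0$ we take $h=r$ on $\{r\ge4\}$.

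Identify a neighborhood of $\Delta$ with a neighborhood of the zero section in $(T^*M,\sum dx\wedge dy)$, using a standard neighborhood of $\Lambda$ at infinity. For small $t>0$, the graph of $t\,dh$ is then a positive pushoff of $\Delta$ with boundary $\Lambda_t$. Fix a small $\delta>0$, let $T$ be the closed $\delta$-disk bundle over $\{r\le5\}$, and put
\[
N_0=\big(\{r\le\delta\}\times\{r\le\delta\}\big)\cup T|_{r\le1},\qquad N=N_0\cup T.
\]
The \emph{wall} $W$ is the closure of $\partial N\setminus T|_{r=5}$. It is compact and disjoint from $\Delta\cup Q$. For $1<c<5$, the slice $T|_{r=c}$ separates $X\setminus W$.

Over each neck, $T^*M$ is the product of $T^*(S^*P)$ with the cotangent bundle of an interval. On the latter we use the coordinate $x=h$ and its conjugate $y$. Fix a compatible almost complex structure $J_0$, of contact type at infinity, for which $x+iy$ is holomorphic on the part of $T$ over each neck.

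Suppose we are given an ordered list of $m$ branes, each equal to $\Delta$, to $G$ or to some $Q_E$. Choose small numbers $t_1>\dots>t_m>0$. Let $\Delta_i$ be the graph of $t_i\,dh$, perturbed slightly near the critical points of $h$ to remove triple intersections. According to the $i$-th entry of the list, let $L_i$ be $\Delta_i$, $\sigma(\Delta_i)$ or $Q_E$, after a small generic Hamiltonian perturbation inside $N_0$.

We shrink the support of $\phi$ first, then the $t_i$, and then the perturbations. The compact $L_i$ now lie in $N_0$. Each non-compact $L_i$ agrees with $\Delta_i$, as a brane, outside $N_0$, and it lies in $\{y=t_i\}$ over the necks. For $i<j$, the generators of $CF(L_i,L_j)$ are of three types:
\begin{itemize}
\item \emph{inner}: those in $N_0$;
\item \emph{middle}: those in $T|_{2<r<4}$;
\item \emph{outer}: those outside $N$.
\end{itemize}
Middle and outer generators occur only if $L_i$ and $L_j$ are both non-compact. They correspond to critical points of $h$ and are graded by the Morse index. By (h3), exactly one of them has degree $0$. It is a middle generator, and we call it $e$. There are no outer generators in $X_0$.

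\subsection{Action}

A \emph{polygon} is a holomorphic map from a disk $S$ with $d+1$ boundary punctures. Its boundary components $\partial_0S,\dots,\partial_dS$, in counterclockwise order, map to $L_{i_0},\dots,L_{i_d}$ with $i_0<\dots<i_d$. The output puncture lies between $\partial_dS$ and $\partial_0S$. The next two lemmas apply equally to strips for the pairs $(\Delta_i,\Delta_j)$.

\begin{lemma}\label{l:wall}
If the support of $\phi$, the $t_i$ and the perturbations are small enough, then no $J_0$-holomorphic polygon meets $W$.
\end{lemma}

\begin{proof}
Fix a compact neighborhood of $W$ disjoint from $\Delta\cup Q$. We may assume that all $L_i$ avoid it. By the monotonicity lemma, a polygon meeting $W$ has area at least some $\hbar>0$, which depends only on $J_0$ and this neighborhood.

By Stokes' theorem, the area of a polygon is at most the sum of the oscillations of the primitives of the Liouville form on $L_1,\dots,L_m$. That form vanishes on $\Delta$ and on $Q$. Shrinking the support of $\phi$ by a factor $\epsilon$ multiplies the primitive of $\phi$ by $\epsilon$. So each oscillation can be made smaller than $\hbar/m$.
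\end{proof}

\subsection{No crossing}

\begin{lemma}\label{l:neck}
Let $u$ be a $J_0$-holomorphic polygon.
\begin{enumerate}[(1)]
\item If its output is inner or middle, then its image lies in $N_0\cup T|_{r\le4}$.
\item If its output is middle or outer, then its image misses $N_0\cup T|_{r<2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a neck, and let $\Sigma\subset T$ be the slice $\{x=c\}$ over its interior, with $c$ generic. By Lemma \ref{l:wall}, $u^{-1}(\Sigma)$ is a compact one-manifold with boundary in $\partial S$. Orient it so that $\{x\circ u<c\}$ is on its left. By the Cauchy--Riemann equations, $y\circ u$ is strictly increasing along it.

There are therefore no closed components. An arc runs from $\partial_aS$ to $\partial_bS$ with $t_{i_a}<t_{i_b}$, which means $a>b$. The part of $\partial S$ on the left of this arc goes counterclockwise from $\partial_bS$ to $\partial_aS$, so it contains only input punctures. Thus the output is on the right of every arc.

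Suppose $u$ meets $\Sigma$. The component of $S\setminus u^{-1}(\Sigma)$ containing the output then borders an arc from the right. As $\Sigma$ separates $X\setminus W$, the output lies on the side of $\Sigma$ towards which $x$ increases. By (h1), this is the outside for the outer neck and the inside for the inner neck. Both claims follow by varying $c$.
\end{proof}

\subsection{Regularity and comparison}

We now replace $J_0$ by regular domain-dependent almost complex structures, $C^\infty$-close to $J_0$ and equal to it outside a compact set. We take them to agree near $N$ for $X$ and $X_0$, and we use the same ones for $(L_i,L_j)$ and for $(\Delta_i,\Delta_j)$. A generic choice of this kind is regular for all these problems at once. If it is close enough to $J_0$, then:
\begin{enumerate}[(C1)]
\item a polygon with inner or middle output lies in the interior of $N$;
\item a polygon with middle or outer output misses $N_0$.
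\end{enumerate}
Indeed, there are only finitely many moduli spaces. A sequence of counterexamples would converge to a tree of $J_0$-holomorphic polygons, with no bubbling by exactness. Apply Lemmas \ref{l:wall} and \ref{l:neck} to its components, starting from the output. They show that the limit satisfies the open condition (C1) or (C2), which is a contradiction.

Let $\cO$ and $\cO_0$ be the resulting directed categories for $X$ and $X_0$.

\begin{prop}\label{p:compare}
\begin{enumerate}[(1)]
\item Setting the outer generators to zero is a strict $A_\infty$ functor $\rho:\cO\to\cO_0$.
\item If one of $a_1,\dots,a_d$ is inner, then $\mu^d(a_d,\dots,a_1)$ is a sum of inner generators.
\item If $L_i,L_j$ are non-compact with trivial local systems, then $\mu^1(e)$ is a sum of inner generators.
\item In $X_0$, let $L_i,L_j$ be non-compact, and give $L_i$ a rank one local system $F$ pulled back from $P$. If $\mu^1(e)$ is a sum of inner generators, then $F$ is trivial.
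\end{enumerate}
\end{prop}

\begin{proof}
Parts (1) and (2) restate (C1) and (C2).

By (C2), the middle and outer components of $\mu^1(e)$ count strips which miss $N_0$. They are therefore the same in $CF(L_i,L_j)$ and in $CF(\Delta_i,\Delta_j)$. In the second complex, $e$ is the only generator of degree $\le0$. With trivial local systems this complex computes $H^*(M)$, so $e$ is closed there. This gives (3).

By (h2), the second complex has no inner generator of degree $1$. Under the hypothesis of (4), $e$ is thus closed in it. So $H^0(M_0;F^\vee)\ne0$, and $F$ is trivial.
\end{proof}

\section{Local identification}\label{s:local}

We now work in $X_0=T^*Q$. Here $\Delta$ is the conormal bundle of the diagonal $i:P\to Q$, and we write $\jmath:Q\setminus P\to Q$ for the inclusion of its complement. The goal is the following statement.

\begin{prop}\label{p:local}
Let $s=s(\phi)\ge0$. In $\Tw\cW(X_0,\Lambda)$ there is an exact triangle
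\[
R\to\Delta_F\to G\to R[1],
\]
where $F$ has rank one and $R$ is as described in Theorem \ref{t:main}.
\end{prop}

\subsection{The three sheaves}

Let $\cD$ be the category of bounded complexes on $Q$ whose cohomology sheaves are local systems on $P$ and on $Q\setminus P$. Let $\mu$ be the microstalk at a point of $\Lambda$, normalized so that $\mu(i_*\K)=\K$. It vanishes on local systems. Put $\cG=\cS(G)$.

\begin{lemma}\label{l:sheaves}
We have $\cS(Q_E)=E$ and $\cS(\Delta_F)=i_*F$. The complex $\cG$ lies in $\cD$, it has $\mu(\cG)\cong\K$, and for every local system $E$ on $Q$,
\begin{equation}\label{eq:vanish}
\Hom(E,\cG[j])=0\ \text{ for }j<s,\qquad \Hom(\cG,E[j])=0\ \text{ for }j<n-s.
\end{equation}
\end{lemma}

\begin{proof}
The first identity is Lemma \ref{l:tensor}, and \eqref{eq:vanish} then follows from Lemma \ref{l:shift}.

By \eqref{eq:ff}, the microstalks of $\cS(\Delta)$ and $\cG$, and their stalks off $P$, are ordinary Floer cohomology groups. In particular they are finite-dimensional. A stalk on $P$ is the fibre of a map from a nearby stalk to a shifted microstalk, so both complexes lie in $\cD$. The branes $\Delta$ and $G$ agree near infinity and meet a linking disk once. So their microstalks are one-dimensional and lie in the same degree.

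A fibre over $Q\setminus P$ misses $\Delta$. Hence $\cS(\Delta)=i_*F_0[a]$ with $F_0$ of rank one, and
\[
H^{*+a}(P;F_0)=HF^*(Q,\Delta)=H^*(P).
\]
The right side is non-zero in degrees $0$ and $n$, which forces $a=0$ and $F_0$ trivial. Every local system on $P$ extends to $Q$, so Lemma \ref{l:tensor} gives $\cS(\Delta_F)=i_*F$.
\end{proof}

\subsection{A perverse $t$-structure}

Following \cite[Section 1.4]{BBD82}, glue a $t$-structure on $\cD$ by setting
\begin{align*}
{}^p\cD^{\le0}&=\{A:\ \jmath^*A\in D^{\le-1},\ i^*A\in D^{\le0}\},\\
{}^p\cD^{\ge0}&=\{A:\ \jmath^*A\in D^{\ge-1},\ i^!A\in D^{\ge0}\}.
\end{align*}
It is bounded and its heart has finite length. The simple objects are $i_*F$ and $\jmath_{!*}(V[1])$, for irreducible local systems $F$ on $P$ and $V$ on $Q\setminus P$.

\begin{lemma}\label{l:simple}
Every simple object of the heart is $i_*F$ or $E[1]$, for an irreducible local system $F$ on $P$ or $E$ on $Q$. The functor $\mu$ is $t$-exact.
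\end{lemma}

\begin{proof}
We first check that an irreducible $V$ extends to a local system $E$ on $Q$. If $n\ge3$, then $\pi_1(Q\setminus P)=\pi_1(Q)$. If $P=S^2$, then $Q\setminus P$ is simply connected. By \eqref{eq:dim}, the only remaining case is $P=\mathbb{RP}^2$, which is a brane only in characteristic $2$. The kernel of $\pi_1(Q\setminus P)\to\pi_1(Q)$ is then
\[
\pi_1\{(x,y)\in S^2\times S^2:x\ne\pm y\}=\Z_2,
\]
and a normal $2$-subgroup acts trivially on an irreducible module in characteristic $2$.

Now $i^*E[1]$ lies in degree $-1$ and $i^!E[1]$ lies in degree $n-1>0$. These bounds characterize the intermediate extension, so $E[1]=\jmath_{!*}(V[1])$. Finally, $\mu$ sends every simple object to a vector space in degree $0$, so it is $t$-exact.
\end{proof}

\subsection{The local triangle}

\begin{proof}[Proof of Proposition \ref{p:local}]
Since $\mu(\cG)\cong\K$, Lemma \ref{l:simple} shows that the perverse cohomology of $\cG$ has exactly one composition factor of the form $i_*F$. It occurs in degree $0$, and $F$ has rank one. All other factors have the form $E[1]$.

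Let $a\le0$ be the lowest degree with ${}^pH^a(\cG)\neq0$, and let $A$ be a simple subobject of ${}^pH^a(\cG)$. There is a non-zero map $A[-a]\to\cG$. If $A=E[1]$, then $\Hom(E,\cG[a-1])\ne0$, which contradicts \eqref{eq:vanish} because $a-1<0\le s$. So $A=i_*F$ and $a=0$. Complete the map to a triangle
\[
\cR\to i_*F\to\cG\to\cR[1].
\]
The perverse cohomology of $\cR[1]$ lies in degrees $\ge0$ and has only factors $E[1]$. Hence the ordinary cohomology sheaves $E_j=\cH^j(\cR)$ are local systems on $Q$, and they vanish for $j<0$.

Suppose $\cR\ne0$, and let $b\ge0$ be the top degree with $E_b\ne0$. The middle term of the exact sequence
\[
\Hom(i_*F,E_b[-b])\to\Hom(\cR,E_b[-b])\to\Hom(\cG,E_b[1-b])
\]
is non-zero. The left term vanishes, as it is a negative Ext group between sheaves. So \eqref{eq:vanish} gives $1-b\ge n-s$, that is, $b\le s-n+1$. Since $\cS$ is fully faithful, Lemma \ref{l:sheaves} turns the triangle and the Postnikov tower of $\cR$ into the required twisted complexes.

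It remains to identify $E_j$ when $\pi_1(P)$ is finite. We use that $F$ is trivial, which is deduced in Lemma \ref{l:F} from the part already proved. Let $\cL$ be the locally constant complex of fibrewise cochains of the endpoint fibration $P^{[0,1]}\to Q$. Its cohomology sheaves have fibres $H^j(\Omega_{x,y}P;\K)$, which are finite-dimensional. The path space retracts onto the constant paths. So restriction to them is a map $\cL\to i_*\K$ which induces isomorphisms on $\Hom(E,-[j])$ for all $E$ and $j$.

The map $\cR\to i_*\K$ therefore lifts to $\cL$, and the cone $C$ of the lift satisfies
\[
\Hom(E,C[j])\cong\Hom(E,\cG[j])=0\qquad(j<s).
\]
Taking for $E$ the lowest cohomology sheaf of $C$ shows that $C$ lies in degrees $\ge s$. Thus $E_j\cong\cH^j(\cL)$ for $j<s$.
\end{proof}

\section{Global identification}\label{s:global}

We prove Theorem \ref{t:main} by carrying the isomorphism $G\simeq\Cone(R\to\Delta_F)$, and its inverse, from $X_0$ to $X$. Put $k=s-n+1$ and apply Section \ref{s:confine} to the list
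\[
Q_k',\dots,Q_0',\quad\Delta',\quad G',\quad Q_k,\dots,Q_0,\quad\Delta,\quad G.
\]
Here $Q_j=Q_{E_j}$, primes denote additional copies, and there are no $Q_j$ if $k<0$. The list is fixed before the support of $\phi$ is shrunk. This is legitimate because shrinking does not change the isomorphism class of $G$. We keep the same names for the perturbed Lagrangians. Until Lemma \ref{l:F} is proved we work only in $X_0$, and $\Delta$ carries the local system $F$.

By (W2) and \eqref{eq:ff}, the functors $\cO\to\cW(X,\Lambda)$ and $\cO_0\to\cW(X_0,\Lambda)$ are quasi-isomorphisms on $hom(L_i,L_j)$ for $i<j$. The same then holds for twisted complexes $A,B$ whenever all terms of $A$ precede all terms of $B$. Each connecting map in the Postnikov tower of $R$ goes from $Q_j$ to a complex built from $Q_{j-1},\dots,Q_0$. By induction, Proposition \ref{p:local} lifts to $\cO_0$. We obtain a twisted complex $Y=\Cone(R\to\Delta)$ on $Q_k,\dots,Q_0,\Delta$, and degree zero cocycles
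\[
g\in hom_{\cO_0}(G',Y),\qquad f\in hom_{\cO_0}(Y,G),
\]
which become isomorphisms in $\Tw\cW(X_0,\Lambda)$. Every entry of the differential of $Y$ has a compact source, and is therefore inner.

\subsection{Lifting degree zero cocycles}

\begin{lemma}\label{l:F}
The local system $F$ is trivial.
\end{lemma}

\begin{proof}
The pair $(G',G)$ is a small perturbation of $\sigma(\Delta_i,\Delta_j)$ for some $i<j$. So $CF^0(G',G)$ is spanned by $e$, and the product of $f$ and $g$ is a non-zero multiple of $e$. By Proposition \ref{p:compare}(2), $f$ cannot be a sum of inner generators. Hence $f=\alpha e+(\text{inner})$ with $\alpha\ne0$.

By the same statement, $\mu^1_{\Tw}(f)=\pm\alpha\,\mu^1(e)+(\text{inner})$. Since $f$ is closed, Proposition \ref{p:compare}(4) applies.
\end{proof}

The functor $\rho$ is bijective on morphism spaces with compact source. The differential of $Y$ and its Maurer--Cartan equation lie in such spaces. So $Y$ is also a twisted complex over $\cO$.

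\begin{lemma}\label{l:lift}
Let $(A,B)$ be one of $(G',Y)$, $(Y,G)$, $(G',G)$, $(\Delta',Y)$, $(\Delta',G)$. Then $\rho$ induces a bijection $\Hom_\cO(A,B)\to\Hom_{\cO_0}(A,B)$.
\end{lemma}

\begin{proof}
Each of $A$ and $B$ has a single non-compact term, and that term is unshifted. Outer generators have positive degree, so $\rho$ is bijective on cochains of degree $\le0$. It suffices to show that $\mu^1_{\Tw}(a)$ has no outer component when $a$ has degree $0$.

Such an $a$ is a multiple of $e$ plus inner generators. By Proposition \ref{p:compare}(2), only $\mu^1(e)$ could contribute an outer component. By Proposition \ref{p:compare}(3), it does not.
\end{proof}

\subsection{Quasi-isomorphisms}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:lift}, $f$ and $g$ lift to cocycles over $\cO$, and their product is non-zero in $\Hom_\cO(G',G)=\K$. We now work in $H^0\Tw\cW(X,\Lambda)$. There $G'\cong G$ by (W3), so this product is an isomorphism. Consequently $Y\cong G\oplus Z$ for some $Z$, and $f$ is the projection.

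Composition with $f$ is bijective on $\Hom(Q_j',-[l])$ for all $j$ and $l$, and also on $\Hom(\Delta',-)$. Indeed, $\rho$ identifies these maps with the corresponding maps for $X_0$, where $f$ is an isomorphism. For $Q_j'$ this holds because the source is compact, and for $\Delta'$ it is Lemma \ref{l:lift}. Therefore
\[
\Hom(Q_{E_j},Z[l])=0\ \text{ for all }j,l,\qquad\Hom(\Delta,Z)=0.
\]
The triangle $\Delta\to Y\to R[1]$ gives $\Hom(Y,Z)=0$. As $Z$ is a summand of $Y$, it is zero.

We have shown that $G\simeq\Cone(R\to\Delta)$ in $\Tw\cW(X,\Lambda)$. Now forget the stop. By (W3), the pushoffs become isomorphic to $\Delta$ and $G_\phi$ themselves.
\end{proof}

\section{Algebraic perspective}\label{s:alg}

It remains to pass from Lagrangians in $X$ to functors on $\cW(M)$, and to identify the functors that arise.

\subsection{Bimodules}

Our bimodules $\cB(K,L)$ over $\cW(M)$ are contravariant in $K$ and covariant in $L$. Equivalently, they are $A_\infty$ functors from $\cW(M)$ to right modules. Put
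\[
\cB_\phi(K,L)=hom(K,\phi L),\qquad \cY_{A,B}(K,L)=hom(B,L)\otimes hom(K,A).
\]
Two auto-equivalences are isomorphic exactly when their bimodules are quasi-isomorphic. By the Yoneda lemma,
\begin{equation}\label{eq:yoneda}
hom(\cY_{A,B},\cB)\simeq\cB(A,B).
\end{equation}

\begin{thm}[{\cite[Theorem 1.5 and Proposition 1.6]{GPS24a}}]\label{t:kunneth}
Pulling back Yoneda modules along the K\"unneth embedding gives an $A_\infty$ functor $\fM$ from $\cW(X)$ to $\cW(M)$-bimodules. It satisfies $\fM(A\times B)\simeq\cY_{A,B}$ for compact branes $A,B$ and, for suitable Floer data, $\fM(\Delta)\simeq\cB_{\id}$.
\end{thm}

Local systems affect this construction only through holonomy weights. Related versions appear in \cite{MWW18,Gan13,Gao17}. The statement about the diagonal has the following standard extension.

\begin{lemma}\label{l:graph}
$\fM(G_\phi)\simeq\cB_\phi$.
\end{lemma}

\begin{proof}
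The bimodule $\fM(A)$ is obtained by wrapping $K$ and $L$ in the complexes $CF(K\times L,A)$. Its structure maps count quilted strips $(u_1,u_2)$ with seam on $A$. For $A=G_\phi$, use Floer data pulled back by $\id\times\phi$ from data for $\Delta$. These satisfy the same conditions at infinity, because $\phi$ has compact support.

The map $(u_1,u_2)\mapsto(u_1,\phi\circ u_2)$ is then a sign-preserving bijection onto the strips with seam on $\Delta$ in which each label $L$ is replaced by $\phi L$. Also, $\phi$ takes cofinal wrappings of $L$ to cofinal wrappings of $\phi L$. So $\fM(G_\phi)$ is the pullback of $\fM(\Delta)$ by $\phi$ in the second variable.
\end{proof}

Applying $\fM$ to Theorem \ref{t:main}, for $s(\phi)\ge0$, gives an exact triangle of bimodules
\begin{equation}\label{eq:bimod}
\fM(R)\to\cB_{\id}\to\cB_\phi\to\fM(R)[1].
\end{equation}

\subsection{Truncation along a Lagrangian}

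\begin{defn}\label{d:trunc}
Let $\cD_{\ge s}$ be the class of bimodules $\cB$ with $H^j\cB(P_E,P_F)=0$ for all $j<s$ and all local systems $E,F$. An \emph{$s$-truncation along $P$} is an exact triangle $\cR\to\cB_{\id}\to\cT$ such that
\begin{enumerate}[(T1)]
\item $\cT\in\cD_{\ge s}$;
\item $\Hom(\cR,\cB)=0$ for all $\cB\in\cD_{\ge s}$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{l:unique}
An $s$-truncation is unique up to isomorphism of triangles. Condition (T2) holds for every $\cR$ obtained by extensions and summands from bimodules $\cY_{P_E,P_F}[-j]$ with $j<s$.
\end{lemma}

\begin{proof}
The class $\cD_{\ge s}$ is stable under $[-1]$. So (T2) gives $\Hom(\cT,\cB)\cong\Hom(\cB_{\id},\cB)$ for all $\cB\in\cD_{\ge s}$. Together with (T1), this is a universal property of the map $\cB_{\id}\to\cT$. The second claim follows from \eqref{eq:yoneda}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:alg}]
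If $s(\phi)=s(\psi)$, then \eqref{eq:bimod} for $\psi^{-1}\phi$ has $R=0$. So $\phi$ and $\psi$ induce isomorphic functors.

Now let $\pi=\pi_1(P)$ be finite and $s=s(\phi)\ge0$. We check that \eqref{eq:bimod} is an $s$-truncation. Floer cohomology of closed exact Lagrangians in a disk cotangent bundle is the same in $T^*P$ and in $M$ \cite[Lemma 7.5]{Sei08}. So (T1) follows from Lemma \ref{l:shift}(1).

The quotient $A$ of $\K[\pi]$ by its radical is defined over the prime field, hence separable. Thus $A\otimes A$ is the semisimple quotient of $\K[\pi\times\pi]$, and every irreducible local system on $Q$ is a summand of an external tensor product. It follows that $\fM(R)$ is obtained by extensions and summands from bimodules $\cY_{P_E,P_F}[-j]$ with $j\le s-n+1<s$. Lemma \ref{l:unique} gives (T2).
\end{proof}

\subsection{Spherical space forms and projective spaces}

\begin{proof}[Proof of Corollary \ref{c:spaceform}]
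Deck transformations act on $\cP$. Since $P$ is compact, $hom(\cP,L)$ and $hom(K,\cP)$ are represented by ordinary Floer complexes, which are finite complexes of free $\K[\Gamma]$-modules. The tensor product in the statement is thus the derived one,
\[
\cR(K,L)=hom(\cP,L)\otimes^{\mathbb L}_{\K[\Gamma]}hom(K,\cP).
\]
Let $\cT$ be the cone of $ev_\Gamma:\cR\to\cB_{\id}$. By Example \ref{e:shift}, Theorem \ref{t:alg} and Lemma \ref{l:unique}, it suffices to verify (T1) and (T2) with $s=n-1$.

By the bar resolution and \eqref{eq:yoneda}, $hom(\cR,\cB)$ is the Hochschild cochain complex of $\K[\Gamma]$ with coefficients in $\cB(\cP,\cP)$. For $\cB\in\cD_{\ge n-1}$, its cohomology lies in degrees $\ge n-1>0$. This is (T2).

For (T1), we start with the pair $(\cP,\cP)$. The algebra $H=HF^*(\cP,\cP)$ is $H^*(S^n)\otimes\K[\Gamma]$ \cite[Section 2.4]{MW19}, which is free over $\K[\Gamma]$ on both sides. So $ev_\Gamma$ induces the multiplication $H\otimes_{\K[\Gamma]}H\to H$. It is surjective, with kernel in degrees $\ge n$. Hence $H^*\cT(\cP,\cP)$ lies in degrees $\ge n-1$.

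In a Morse model, every $\cT(P_E,P_F)$ lies in degrees $\ge-1$. Let $j$ be the least degree in which one of them has cohomology, and let $E,F$ realize it. Choose a surjection $\K[\Gamma]^a\to E$ and an injection $F\to\K[\Gamma]^b$. By the minimality of $j$, the associated long exact sequences give injections
\[
H^j\cT(P_E,P_F)\hookrightarrow H^j\cT(\cP,P_F)^a\hookrightarrow H^j\cT(\cP,\cP)^{ab}.
\]
So $j\ge n-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:proj}]
Write $H=H^*(P;\K)=\K[u]/u^{m+1}$, so that $n=dm$, and put $\cY=\cY_{P,P}$. By \eqref{eq:yoneda}, the class $u\otimes1-1\otimes u$ defines a map $\theta:\cY[-d]\to\cY$, and $ev\circ\theta=0$. So $ev$ extends to $\cR=\Cone(\theta)$. The extension is unique, since $\Hom(\cY[1-d],\cB_{\id})=H^{d-1}(P)=0$. Its cone $\cT$ is the $\mathbb P$-twist.

We verify (T1) and (T2) with $s=n+d-2$. The bimodule $\cR$ is an extension of $\cY[1-d]$ by $\cY$, and $d-1<s$. This gives (T2).

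As $P$ is simply connected, (T1) concerns only $\cT(P,P)$. On $H^*\cY(P,P)=H\otimes H$, the map $\theta$ is multiplication by $u\otimes1-1\otimes u$. Its cokernel is mapped isomorphically onto $H$ by $ev$. The two long exact sequences therefore give
\[
H^j\cT(P,P)\cong\ker(\theta)\cap(H\otimes H)^{j+2-d}.
\]
In degrees $\le n$, the ring $H\otimes H$ agrees with a polynomial ring. So $\theta$ is injective in degrees $<n$, and $H^j\cT(P,P)=0$ for $j<n+d-2$. Example \ref{e:shift}, Theorem \ref{t:alg} and Lemma \ref{l:unique} finish the proof.
\end{proof}

\subsection{A categorical Bott theorem}

\begin{proof}[Proof of Corollary \ref{c:bott}]
(1) By Theorem \ref{t:alg}, both actions factor through $s$. On $\cW(M)$, the functor determines $s(\phi)$ through its value on $P$. So the first image is isomorphic to the image of $s$.

For the second, we must show that $\phi$ is not a shift on $\cF(M_P)$ when $s=s(\phi)>0$. The shift would have to be $[-s]$. Let $S\subset M_P$ be the sphere, which meets $P$ transversally in one point. The point of $(S\times S)\cap Q$ has degree $n$, so $\fM(R)(S,S)$ has cohomology in degrees $\ge n$. By \eqref{eq:bimod}, $HF^0(S,S)$ injects into $HF^0(S,\phi S)$. But $HF^0(S,S[-s])=0$.

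(2) By (1), there is a $\phi$ with $s=s(\phi)>0$. We work in $T^*P$ with background class $w_2(P)$, where $CF(T_x,\phi P)$ is defined over $\Z$. Its cohomology has rank one over every field, so $s$ does not depend on the field.

Fix a field $\K$. The fibre $T_x$ generates $\cW(T^*P)$, and $A=hom(T_x,T_x)$ has cohomology $H_{-*}(\Omega P;\K)$ \cite{Abo12b}. This lies in non-positive degrees, with $H^0=\K$, and $P$ corresponds to the augmentation module. The group
\[
HF^*(\phi T_x,P)\cong HF^*(T_x,\phi^{-1}P)\cong HF^*(T_x[-s],P)
\]
is one-dimensional. So the minimal semi-free resolution of the $A$-module $\phi T_x$ has a single generator, and $\phi T_x\simeq T_x[-s]$.

Evaluate \eqref{eq:bimod} on $(T_x,T_x)$. Its first term has finite-dimensional cohomology, so $H_j(\Omega P;\K)\cong H_{j+s}(\Omega P;\K)$ for large $j$. The Betti numbers of $\Omega P$ are therefore bounded. For a simply connected finite complex whose cohomology ring needs at least two generators, they are unbounded. This is due to Sullivan \cite{Sul75} over $\mathbb Q$ and to McCleary \cite{McC87} over $\mathbb F_p$. Hence $H^*(P;\K)$ is generated by one element, for every prime field $\K$.

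That element has degree at least $2$, so the mod $p$ cohomology is never non-zero in two consecutive degrees. Thus $H^*(P;\Z)$ is torsion free. Let $u$ generate its first non-zero group of positive degree. The powers of $u$ form a basis modulo every prime, and hence over $\Z$.

(3) Suppose $s(\phi)>0$. Then $R\ne0$ in Theorem \ref{t:main}, so $s(\phi)\ge n-1$. By Example \ref{e:shift}, we have $0<s(\tau_P)<2(n-1)$. So $s(\tau_P)$ is not a proper multiple of another positive value of $s$, and it generates the image of $s$.
\end{proof}

\end{document}
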